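# The late-time exterior of a dynamical extreme black hole

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading late-time behavior of dynamical extreme Reissner–Nordström (DERN) black holes, from the event horizon to null infinity, in the full spherically symmetric Einstein–Maxwell–scalar theory. Starting from the decay bounds of Angelopoulos, Kehle and Unger, we prove explicit asymptotic formulas for the scalar and a $u^{-5}$ law for the Bondi mass. We prove that the throat approaches an explicit solution of Jackiw–Teitelboim (JT) gravity. The flux through the ${\rm AdS}_2$ boundary is a free input in the JT description of Porfyriadis, Rosen and Tsaraktsidis. We compute its leading coefficient and show that it can have either sign. Finally, we show that backreaction creates an Aretakis constant from data that have none, so that the scalar decays one power more slowly than linear theory predicts.

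## I. Introduction

Extreme black holes are studied in high-energy physics through their ${\rm AdS}_2$ throats, where JT gravity makes backreaction solvable [1, 2]. In mathematical relativity they are studied through the Aretakis instability [3]. The two subjects meet in DERN black holes. These solutions settle down to extreme Reissner–Nordström (ERN), while a transverse derivative of the scalar on the horizon tends to a constant $H$.

DERNs were found numerically by Murata, Reall and Tanahashi [4], who saw the scalar decay like a test field. Angelopoulos, Kehle and Unger constructed them rigorously [5] and later proved that they form the black hole threshold near ERN [6]. Ref. [5] gives upper bounds on decay and proves that $H$ exists. It also shows that its energy decay rates are sharp near the horizon, and we claim no novelty for the $1/v$ tail on the horizon itself. It does not obtain sharp pointwise decay throughout the exterior. Complete late-time asymptotics on ERN are known for test fields [7–11].

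Porfyriadis, Rosen and Tsaraktsidis [12] proposed a closed form for the late-time throat of DERN in JT gravity. Their boundary conditions are read off from the linear theory, and their solution contains a free wave profile and a free boundary flux of strength $A$. They leave open the derivation of the boundary conditions and the matching of the flux to null infinity.

In this paper we solve both problems, at leading order, in the non-linear four-dimensional theory. Set the charge to one and let $\bar r(u,v)$ be the area radius of ERN. Let $M_B$ be the Bondi mass, $u_B$ the Bondi time and $\psi_{\mathcal I}$ the radiation field. For compactly supported data put

$$\beta=-2\int M_B\,\psi_{\mathcal I}\,du_B,\qquad \alpha=\beta-4H .$$

We prove that, when $H\neq0$,

$$\phi\simeq-\frac{4H}{(\bar r-1)uv}\quad\text{(horizon to finite radius)},\qquad r\phi\simeq\frac{\alpha}{u^2}-\frac{\beta}{v^2}\quad\text{(far region)},\tag{1}$$

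$$r\simeq\bar r-\frac{\phi^2}{12}\quad\text{(throat)},\qquad M_B-1\simeq\frac{2\alpha^2}{5u^5},\qquad A=48H(\beta-2H).\tag{2}$$

We also obtain the scalar and the throat geometry when $H=0$.

Section II reviews the JT description and states the result we take from [5]. Section III derives the tails of the scalar, Eqs. (18), (26) and (29). Section IV derives the mass function (31)–(32), the JT throat (34) and the flux (39). It ends by computing the constants for small data.

## II. Late-time tails and DERN

We use the normalization of [12], in which the scalar contributes $\nabla_\mu\phi\nabla_\nu\phi-\frac12g_{\mu\nu}(\nabla\phi)^2$ to the Einstein tensor. Subscripts $u,v,t,x$ denote derivatives, and

$$t=\tfrac12(u+v),\quad x=\tfrac12(v-u),\quad p=\min(u,v),\quad q=\max(u,v),\quad\langle x\rangle=1+|x| .$$

### A. ERN and the JT description

The ERN metric is $-D\,du\,dv+\bar r^2d\Omega^2$, where

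$$\frac{d\bar r}{dx}=D=\frac{\rho^2}{\bar r^2},\qquad \rho=\bar r-1 .\tag{3}$$

A test field $\psi=\bar r\phi$ obeys

$$4\psi_{uv}+V\psi=0,\qquad V=2\rho^3/\bar r^6=O(\langle x\rangle^{-3}).\tag{4}$$

The static solutions are $\bar r$ and $w=\bar r/\rho$. Their $x$-derivatives are $\bar r'=D$ and $w'=-\bar r^{-2}$.

As $x\to-\infty$ we have $\rho\sim2/(u-v)$, and the metric becomes ${\rm AdS}_2\times{\rm S}^2$ in Poincaré coordinates. In JT gravity, a scalar $f(v)-f(u)$ produces the extreme dilaton [1, 12]

$$\Phi=2\rho+\Phi_{\rm bal},\qquad \Phi_{\rm bal}=-\frac1{u-v}\int_v^u(u-s)(s-v)f'(s)^2\,ds,\tag{5}$$

where $\Phi$ models $r^2-1$. Ref. [12] adds a term sourced by a net flux $\delta\mathcal T$ into the throat. It requires the boundary value of the scalar to vanish to third order at $U=\pi/2$, where $u=\tan U$. Its example with $H\ne0$ has $\delta\mathcal T=-A(\pi/2-U)^2$, with $A$ arbitrary above a positive lower bound.

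### B. DERN in the four-dimensional theory

Write the metric as $ds^2=2K\nu\,du\,dv+r^2d\Omega^2$, where $\nu=r_u<0$. Let $\varpi$ be the renormalized Hawking mass, and define

$$\lambda=r_v,\quad Y=\nu^{-1}\partial_u,\quad \psi=r\phi,\quad \mathcal D=1-\frac{2\varpi}r+\frac1{r^2},\quad k=\frac{\varpi-1/r}{r^2}.\tag{6}$$

The field equations give

$$\lambda=\tfrac12K\mathcal D,\quad \nu_v=Kk\nu,\quad Y\log K=\tfrac12r(Y\phi)^2,\quad \varpi_v=\frac{r^2\phi_v^2}{2K},\quad Y\varpi=\tfrac14\mathcal Dr^2(Y\phi)^2,\tag{7}$$

$$4\psi_{uv}+\mathcal V\psi=0,\qquad \mathcal V=-4Kk\nu/r.\tag{8}$$

On ERN, $K=1$, $\nu=\bar\nu=-D/2$ and $k=\bar k=\rho/\bar r^3$.

Data are posed on an ingoing cone $\Sigma_1=\{v=1\}$ and an outgoing cone $\Sigma_2=\{u=1\}$, which meet at $r=\Lambda\approx100$. We fix the gauge by $K=1$ and $u=v$ on $\Gamma=\{r=\Lambda\}$, and we take $\bar r=\Lambda$ at $x=0$. The horizon $\mathcal H^+$ is $u=\infty$ and null infinity $\mathcal I^+$ is $v=\infty$.

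We use the following part of the stability theorem of [5].

**Stability of ERN [5].** *Fix a small $\delta>0$. For scalar data of sufficiently small size $\epsilon$ in a weighted $C^1$ norm, the mass at $\Sigma_1\cap\Sigma_2$ can be chosen so that the solution has a complete $\mathcal I^+$ and a regular horizon, and so that on and outside $\mathcal H^+$*

$$|r-\bar r|\lesssim\epsilon^2p^{-2+\delta},\quad|\varpi-1|\lesssim\epsilon^2p^{-3+\delta},\quad|K-1|+\Big|\frac\nu{\bar\nu}-1\Big|\lesssim\epsilon^2p^{-1+\delta},\quad|\psi|\lesssim\epsilon\,p^{-1+\delta}.\tag{9}$$

Up to constant factors and shifts, [5] uses the same $v$, but uses $u_B$ in place of $u$. Evaluating its bounds on $\Gamma$, where our gauge has $\nu=-\mathcal D/2$, gives $u=u_B+{\rm const}+O(\epsilon^2u^{-2+\delta})$ and $du/du_B=1+O(\epsilon^2u^{-1+\delta})$. The bounds therefore carry over to our gauge.

By a DERN we mean any of these solutions whose data are smooth and have a finite limit

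$$\ell=\lim_{r\to\infty}r^3\partial_r\psi\quad\text{on }\Sigma_2 .$$

Compactly supported data have $\ell=0$. Until Section IV D, constants may depend on the solution. Unless stated otherwise, $o(\cdot)$ refers to $p\to\infty$, uniformly in the region named.

We divide the exterior into a central region $\mathcal C=\{q\le2p\}$ and two wave zones, $\mathcal W_H=\{u\ge2v\}$ and $\mathcal W_I=\{v\ge2u\}$. Eq. (9) gives $|k-\bar k|\lesssim p^{-2+\delta}r^{-2}$, and hence

$$|\mathcal V-V|\lesssim\frac{p^{-1+\delta}}{\langle x\rangle^3}\ \text{ in }\mathcal C,\qquad|\mathcal V|\lesssim\frac{u^{-1}+v^{-2+\delta}}{u^2}\ \text{ in }\mathcal W_H,\qquad|\mathcal V|\lesssim v^{-3}\ \text{ in }\mathcal W_I.\tag{10}$$

## III. Emergence of the tails

We alternate between integration along light rays in the wave zones and an estimate in the central region, in the spirit of Luk and Oh [13]. The central estimate comes from a compactness argument, which avoids commuting the non-linear equations.

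### A. The central region is quasi-static

On each side of $x=0$ we use $(p,q)$ as coordinates. Thus $\Psi_q$ means $\Psi_v$ for $x\ge0$ and $\Psi_u$ for $x\le0$.

**Lemma 1.** *Let $\Psi$ be a $C^1$ solution of (4) on $\{p\le0\}$, with $|\Psi|\lesssim\langle x\rangle$. Suppose that on both sides of $x=0$*

$$\Psi_q(p,q)=-\tfrac14\int_{-\infty}^p(V\Psi)(s,q)\,ds.\tag{11}$$

*Then $\Psi=0$.*

*Proof.* Eq. (11) gives $|\Psi_q|\lesssim\langle x\rangle^{-1}$, so $|\Psi|\lesssim\langle x\rangle^{1/2}$. A second use gives $|\Psi_q|\lesssim\langle x\rangle^{-3/2}$, so $\Psi$ is bounded.

Put $\xi=\bar r\,\partial_v(\Psi/\bar r)$ and $\zeta=\bar r\,\partial_u(\Psi/\bar r)$. Then $\xi_u=-D\zeta/2\bar r$ and $\zeta_v=D\xi/2\bar r$. The standard $r^{-3}$ Morawetz multiplier gives

$$\partial_u\big[(2-\bar r^{-3})\xi^2\big]+\partial_v\big[(2+\bar r^{-3})\zeta^2\big]=-\frac D{2\bar r^4}\big(3\xi^2+3\zeta^2-4\xi\zeta\big)\le-\frac D{2\bar r^4}(\xi^2+\zeta^2).$$

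Define

$$\mathcal E(s)=\int_s^\infty(2-\bar r^{-3})\,\xi^2(s,v)\,dv+\int_s^\infty(2+\bar r^{-3})\,\zeta^2(u,s)\,du .$$

Both integrands are $O(\langle x\rangle^{-2})$ uniformly in $s$, so $\mathcal E$ is bounded. Integrate the inequality over $\{s_1\le p\le s_2,\ q\le R\}$, drop the non-negative flux through $q=R$, and let $R\to\infty$. This shows that $\mathcal E$ is non-increasing and that $D\bar r^{-4}(\xi^2+\zeta^2)$ is integrable over $\{p\le0\}$.

The integral of this last quantity over $\{p=s_j\}$ therefore tends to zero for some sequence $s_j\to-\infty$. With the uniform $\langle x\rangle^{-2}$ bound, this gives $\mathcal E(s_j)\to0$. Hence $\mathcal E=0$ and $\xi=\zeta=0$. So $\Psi$ is a multiple of $\bar r$, and it vanishes because it is bounded. ∎

**Lemma 2.** *Let $b>0$, and let $\Psi$ be a smooth solution of $4\Psi_{uv}+W\Psi=F$ in $\mathcal C$, where $W-V=o(\langle x\rangle^{-3})$ and $|F|\lesssim\langle x\rangle^{-1}p^{-b-1/2}$.*

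*(i) If $|\Psi_q|\lesssim q^{-b}$ on the two edges $q=2p$, then $|\Psi_u|+|\Psi_v|\lesssim p^{-b}$ and $|\Psi|\lesssim\langle x\rangle p^{-b}$ in $\mathcal C$.*

*(ii) Suppose that $v^b\Psi_v\to L_I$ on $v=2u$ and $u^b\Psi_u\to L_H$ on $u=2v$. Let $S=2L_I\bar r+2L_Hw$. Then $t^b\Psi\to S$ for bounded $x$, and in all of $\mathcal C$*

$$v^b\Psi_v=\tfrac12S'+o(1),\qquad u^b\Psi_u=-\tfrac12S'+o(1).\tag{12}$$

*Proof.* Integration along light rays gives

$$\Psi_q(p,q)=\Psi_q(q/2,q)+\tfrac14\int_{q/2}^p(F-W\Psi)(s,q)\,ds,\qquad\Psi_p(p,q)=\Psi_p(p,p)+\tfrac14\int_p^q(F-W\Psi)(p,s)\,ds.\tag{13}$$

At $x=0$, the derivative $\Psi_p$ of one side is $\Psi_q$ of the other.

(i) Let $N(R)$ be the maximum of $p^b\big(|\Psi_q(p,q)|+|\Psi(p,p)|\big)$ over both sides of $\mathcal C\cap\{p\le R\}$. On this set $|\Psi|\lesssim N\langle x\rangle p^{-b}$, and (13) gives $|\Psi_p|\lesssim(N+1)p^{-b}$. So it suffices to bound $N$.

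Suppose $N$ is unbounded. Choose $R_j\to\infty$ so that $N(R_j)$ is attained at $p=R_j$, and set

$$\Psi_j(u,v)=R_j^b\,\Psi(u+R_j,v+R_j)/N(R_j).$$

These functions are uniformly bounded and uniformly Lipschitz on compact subsets of $\{p\le0\}$. A subsequence converges locally uniformly to some $\Psi_\infty=O(\langle x\rangle)$.

Consider the first equation of (13) for $\Psi_j$, with $p$ in a bounded range. The edge term and the $F$ term tend to zero uniformly in $q$. The remaining integrand is $O(\langle x\rangle^{-2})$ uniformly in $j$, because the weight $p^b$ changes by at most $2^b$ along the ray. By dominated convergence and the second equation, the convergence is locally $C^1$, and $\Psi_\infty$ satisfies (4) and (11).

Lemma 1 gives $\Psi_\infty=0$. The same domination then shows that $\partial_q\Psi_j(0,q)\to0$ uniformly in $q$. Since also $\Psi_j(0,0)\to0$, this contradicts the choice of $R_j$.

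(ii) Take any $R_j\to\infty$ and repeat the argument without dividing by $N$. Every limit satisfies (11) with $L_I$ added on the side $x\ge0$ and $L_H$ added on the side $x\le0$. So does $S$, and Lemma 1 gives $\Psi_\infty=S$. This proves the claims for bounded $x$. The parts of the integrals (13) with $|x|\ge X$ contribute $(O(1/X)+o(1))\,p^{-b}$, and $S'$ varies by $O(1/X)$ there. Hence (12) is uniform. ∎

### B. The tail of the Aretakis constant

The data obey $|\psi_u|\lesssim u^{-2}$ on $\Sigma_1$ and $|\psi_v|\lesssim v^{-3}$ on $\Sigma_2$. Since $\psi$ is bounded, (8) and (10) give $|\psi_q|\lesssim q^{-2}$ in both wave zones. So Lemma 2(i) applies with $b=2$, $W=\mathcal V$ and $F=0$.

In a wave zone, $\psi_p(p,q)$ differs from its edge value $\psi_p(p,2p)$ by $O(p^{-2}\sup_q|\psi|)$. We use this repeatedly to extend estimates from $\mathcal C$. Here it yields, everywhere,

$$|\psi_u|+r|\phi_u|\lesssim u^{-2},\qquad|\psi_v|\lesssim v^{-2},\qquad|\psi|\lesssim\frac{\langle x\rangle}{uv}.\tag{14}$$

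In particular, $Y\phi$ is bounded for $x\le0$.

Let $\eta(v)=Y\psi|_{\mathcal H^+}$. Eqs. (7) and (8) give

$$\eta'=-Kk\,(\eta-\phi).\tag{15}$$

On the horizon $k=O(v^{-2+\delta})$, so $\eta=H+O(v^{-1+\delta})$ for a constant $H$, as in [5].

Fix $R$ and let $u\to\infty$. By (9), $u^2\psi_u(u,R)=-2H+O(R^{-1+\delta})+o(1)$. By (10) and (14), $u^2\int_R^{u/2}|\mathcal V\psi|\,dv\lesssim R^{-1+\delta}$. Since $R$ is arbitrary,

$$u^2\psi_u=-2H+o(1)\quad\text{in }\mathcal W_H.\tag{16}$$

In $\mathcal W_I$, Eqs. (10) and (14) give $|\psi_v|\lesssim v^{-3}\log v$. Lemma 2(ii) thus applies with $L_H=-2H$, $L_I=0$ and $S=-4Hw$. Throughout the exterior,

$$v^2\psi_v=\frac{2H}{\bar r^2}+o(1),\qquad u^2\psi_u=-\frac{2H}{\bar r^2}+o(1).\tag{17}$$

For bounded $x$ we have $t^2\psi\to-4Hw$. For $x\to-\infty$, integrating (17) from $\Gamma$ gives $\psi=-(2H+o(1))(1/v-1/u)$, and $w\sim|x|$. Together these say

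$$\boxed{\ \phi=-\frac{4H+o(1)}{\rho\,uv}\quad\text{for }x\le0.\ }\tag{18}$$

This includes the horizon, where $\rho u=2$.

### C. Out to null infinity

**The constant $\beta$.** Integrating the $K$ equation from $\Gamma$ and using (14) gives

$$|K-1|\lesssim\langle x\rangle v^{-2}\quad(x\le0),\qquad|K-1|\lesssim u^{-2}v^{-1}\quad(x\ge0).\tag{19}$$

For $x\ge0$, Eqs. (8), (10) and (14) give $|\psi_v|\lesssim v^{-3}\log 2v+v^{-2}\langle x\rangle^{-1}$. Hence $|\psi|\lesssim u^{-3/2}$ there.

As $v\to\infty$ at fixed $u$, we have $K\to1$. By (7), $\psi$, $\varpi$ and $-2\nu$ converge to $\psi_{\mathcal I}$, $M_B$ and $\gamma=du_B/du$. So $v^3\mathcal V\to16\gamma M_B$, and $v^3\psi_v\to4\ell$ on $\Sigma_2$. Integrating (8) in $u$, dominated convergence gives

$$v^3\psi_v=2\beta+o(1)\ \text{ in }\mathcal W_I,\qquad\beta=2\ell-2\int_{\mathcal I^+}M_B\,\psi_{\mathcal I}\,du_B.\tag{20}$$

Up to normalization, $\beta$ is the quantity that Luk and Oh introduced for sub-extreme black holes [14].

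**A better bound on the potential.** Eq. (19) gives $|Kk-\bar k|\lesssim p^{-2+\delta}r^{-2}$. The function $\omega=\log(\nu/\bar\nu)$ obeys $\omega_v=Kk-\bar k$, and on $\Gamma$ it equals $\log(\mathcal D/D)=O(t^{-3+\delta})$. Therefore

$$|\omega|\lesssim\langle x\rangle p^{-2+\delta},\qquad|\mathcal V-V|\lesssim\langle x\rangle^{-2}p^{-2+\delta}\quad\text{in }\mathcal C.\tag{21}$$

So in $\mathcal C$ we have $4\psi_{uv}+V\psi=F$, with $F=(V-\mathcal V)\psi=O(\langle x\rangle^{-1}p^{-4+\delta})$.

**One more derivative in $\mathcal W_H$.** From (7),

$$Y(Kk)=K\Big[\big(\tfrac12rk+\tfrac14\mathcal D\big)(Y\phi)^2+\frac3{r^4}-\frac{2\varpi}{r^3}\Big],\tag{22}$$

which is bounded for $x\le0$. Subtract the ERN version of this equation and use (9), (14), (19) and (21). We find that $\partial_u(Kk-\bar k)$ is $O(\langle x\rangle^{-1}u^{-2+\delta})$ in the inner half of $\mathcal C$, and $O(u^{-2}v^{-1+\delta})$ in $\mathcal W_H$.

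The derivative of $\omega$ along $\Gamma$ is $O(|\varpi_t|)=O(t^{-4})$. Differentiating $\omega=\omega(u,u)-\int_v^u(Kk-\bar k)(u,s)\,ds$ therefore gives $\omega_u=O(u^{-2+\delta}\log u)$ in $\mathcal W_H$. It follows that

$$\partial_u\log(u^2|\nu|)=2/u-\bar k+\omega_u$$

is $O(1/u)$ in $\mathcal W_H$, and is $o(1/u)$ as $u\to\infty$ at fixed $v$.

Now differentiate the identity

$$u^2\psi_u=(u^2\nu\,Y\psi)(u,1)+\int_1^v(u^2\nu\,Kk\phi)(u,s)\,ds$$

with respect to $u$. Derivatives of $Y\psi$ and $Kk\phi$ contribute $O(u^{-2}\log u)$. Derivatives of $u^2\nu$ contribute $o(1/u)$ by dominated convergence, because $|k\phi|\lesssim s^{-2}$. With (16), we obtain $\psi_{uu}=(4H+o(1))u^{-3}$ in $\mathcal W_H$.

**The time derivative.** Define

$$\Psi_1=\psi(u+1,v+1)-\psi(u,v),\qquad\Psi_2=\psi(u,v)-\int_0^1\psi(u+s,v+s)\,ds,$$

so that $\psi_t=\Psi_1+\partial_t\Psi_2$. By (21), both functions satisfy the equation in Lemma 2 with $W=V$ and $b=3$. Near the edges $\psi_{uv}=O(p^{-4})$. So (20) gives $L_I=0$ for both, and the formula for $\psi_{uu}$ gives $L_H=4H$ for $\Psi_1$ and $L_H=-2H$ for $\Psi_2$. By (12), $\partial_t\Psi_2=o(t^{-3})$ for bounded $x$. Hence

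$$|\psi_t|\lesssim\langle x\rangle t^{-3}\ \text{ in }\mathcal C,\qquad t^3\psi_t\to8Hw\ \text{ for bounded }x.\tag{23}$$

**The outer profile.** Put $\chi=\psi/w$, $P_+=w^2\chi_v$ and $P_-=w^2\chi_u$. Then

$$\partial_uP_+=\frac{\psi_t}{2\bar r^2}+\frac{wF}4,\qquad\partial_vP_-=-\frac{\psi_t}{2\bar r^2}+\frac{wF}4,\qquad P_++P_-=w\psi_t.\tag{24}$$

In the outer half of $\mathcal C$, integrate the first equation from the edge $v=2u$, where $v^3P_+\to2\beta$. Integrate the second from $\Gamma$, where the third relation supplies $P_-$. The $F$ terms contribute $o(t^{-3})$.

Let $m$ be the maximum of $u^3|\psi_t|$ over the part of this region with $u\le R$. By (23), $|\psi_t|\lesssim u^{-3}\min(\langle x\rangle,m)$ there, so (24) gives $m\lesssim1+\log(2+m)$. Thus $m$ is bounded independently of $R$.

We may now use dominated convergence in (24). Since $\int_x^\infty w\bar r^{-2}dx=\frac12(w^2-1)$, we find, with $\alpha=\beta-4H$,

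$$v^3P_+=2\beta+4H(w^2-1)+o(1),\qquad u^3P_-=-2\alpha+4H(w^2-1)+o(1).\tag{25}$$

These extend to $\mathcal W_I$ by (20) and the bound $|\psi|\lesssim u^{-3/2}$. They extend to any bounded range of negative $x$ by (23) and (24). Integrating $\chi_v$ from $\Gamma$, where $t^2\chi\to-4H$, gives for every fixed $X$

$$\boxed{\ r\phi=\frac{\bar r}{\bar r-1}\Big(\frac\alpha{u^2}-\frac\beta{v^2}\Big)+o(u^{-2})\quad\text{for }x\ge-X.\ }\tag{26}$$

In particular $u_B^2\psi_{\mathcal I}\to\alpha$, so $H$ can be measured at infinity:

$$H=\frac\ell2-\frac12\int_{\mathcal I^+}M_B\,\psi_{\mathcal I}\,du_B-\frac14\lim_{u_B\to\infty}u_B^2\,\psi_{\mathcal I}.\tag{27}$$

This is the non-linear version of the test-field formula of [10].

### D. Vanishing Aretakis constant

Suppose $H=0$. Integrating (15) from infinity gives $\eta=O(v^{-2+\delta})$. Put $Z=\psi_u-\nu\eta$ and $G=Kk(\phi-\eta)$. Eqs. (7), (8) and (15) give $Z_v=\nu\,[G(u,v)-G(\infty,v)]$.

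In $\mathcal W_H$ we have $r(u,v)-r(\infty,v)\lesssim1/u$. Together with (22), this gives

$$|Z_v|\lesssim u^{-3}\sup_{s\ge u}\big(|\phi|+|\eta|+|k\,Y\phi|\big)(s,v).\tag{28}$$

Smoothness of the data gives $Z(u,1)=O(u^{-3})$. We now use (28) three times.

1. With (14), it gives $Z=O(u^{-3}\log u)$. Lemma 2(i) with $b=5/2$, followed by integration of $\psi_u$ across $\mathcal W_H$, gives $|\phi|\lesssim v^{-3/2}$ for $x\le0$.
2. With this bound, it gives $Z=O(u^{-3})$. Hence $rY\phi=\eta+Z/\nu-\phi=O(1/v)$ in $\mathcal W_H$.
3. With both bounds, it gives $|Z_v|\lesssim u^{-3}v^{-3/2}$.

Thus $u^3Z(u,v)=u^3Z(u,R)+O(R^{-1/2})$ for $R\le v\le u/2$. For fixed $R$ and $u\to\infty$, Taylor expansion of $Y\psi$ at the horizon gives

$$u^3Z(u,R)=-4\big(1+O(R^{-1+\delta})\big)\,Y^2\psi(\infty,R)+o(1).$$

These two statements show that $Y^2\psi(\infty,R)$ is bounded and Cauchy as $R\to\infty$. Call its limit $H_2$. They also show that $u^3Z=-4H_2+o(1)$ in $\mathcal W_H$.

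Lemma 2(ii) now applies with $b=3$ and $S=4\beta\bar r-8H_2w$. The term $\nu\eta$ contributes only $O(v^{-3+\delta})$ to $\psi$ in $\mathcal W_H$. Integrating from $\Gamma$ as before, we get throughout the exterior

$$\boxed{\ r\phi=\big[2\beta\bar r-4H_2w+o(\langle x\rangle)\big]\frac{u+v}{u^2v^2}\qquad(H=0).\ }\tag{29}$$

We can summarize both cases in the throat. Set $n=1$ and $H_1=H$ if $H\ne0$, and set $n=2$ if $H=0$. Let

$$f(s)=-2H_n\,s^{-n}.$$

For $x\le0$ we have $|\lambda|\lesssim\langle x\rangle^{-2}+v^{-3+\delta}$ and $|\phi|\lesssim\langle x\rangle/uv^n$, so our estimates on derivatives of $\psi$ pass to $\phi$. They give $|\phi_v|\lesssim v^{-n-1}$ and $|\phi_u|\lesssim u^{-2}v^{1-n}$. As $v\to\infty$ and $x\to-\infty$,

$$\phi=f(v)-f(u)+o(v^{-n}),\quad\phi_v=f'(v)+o(v^{-n-1}),\quad\phi_u=-f'(u)+o(u^{-2}v^{1-n}).\tag{30}$$

## IV. JT in DERN

### A. The mass function

On $\mathcal I^+$, Eq. (7) reads $dM_B/du=-(\partial_u\psi_{\mathcal I})^2/2\gamma$. By (9), $\gamma\to1$ and $M_B\to1$. By (25), $u^3\partial_u\psi_{\mathcal I}\to-2\alpha$. Hence

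$$\boxed{\ M_B=1+\frac{2\alpha^2+o(1)}{5u^5}.\ }\tag{31}$$

To move inwards we integrate $\varpi_v=r^2\phi_v^2/2K$ in the region $x\ge-X$. There, by (9) and (19), $K-1=O(u^{-2})$ and

$$r\phi_v=\bar r\,\partial_v(\chi/\rho)+O(u^{-4+\delta}/r).$$

The first term on the right is $O(v^{-3}+u^{-2}/r)$. Replacing $r^2\phi_v^2/K$ by its square therefore changes the integral by $O(u^{-6+\delta})$. That square obeys the identity

$$\bar r^2\big[\partial_v(\chi/\rho)\big]^2=\frac{P_+^2}{w^2}-\partial_v\Big(\frac{\chi^2}{2\rho}\Big).$$

Using (25) and $w-1=O(\langle x\rangle^{-1})$, we obtain

$$\varpi=1-\frac{\chi^2}{4\rho}+\frac25\Big(\frac{\alpha^2}{u^5}-\frac{\beta^2}{v^5}\Big)+o(u^{-5})\quad\text{for }x\ge-X.\tag{32}$$

### B. The throat

On $\Gamma$, Eq. (32) gives $\varpi-1=O(t^{-4})$. If $H=0$ it gives $\varpi-1=o(t^{-5})$, because then $\alpha=\beta$ and $\chi=O(t^{-3})$. Integrating (7) inwards from $\Gamma$ and using (30), we find for $x\le0$

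$$\varpi-1=-\frac12\int_v^uf'(s)^2ds+o(v^{-2n-1}),\qquad K-1=-\frac14\int_v^u(s-v)^2f'(s)^2ds+o(v^{1-2n}).\tag{33}$$

Any bounded range of $x$, where (30) does not apply, contributes only $O(v^{-2n-2})$ to these integrals.

Let $y=r-\bar r$, which vanishes on $\Gamma$. The equations $\lambda=K\mathcal D/2$ and $D_v=\bar kD$ give

$$\partial_v\Big(\frac yD\Big)=\frac{K-1}2-\frac{K(\varpi-1)}{rD}+c\,\frac yD,\qquad|c|\lesssim|K-1|\,\bar k+|y|\lesssim v^{-2+\delta}.$$

The integrating factor is $1+O(v^{-1+\delta})$.

Fix any $a>1$ and work in the region $u\ge av$. There $D=(4+o(1))/(u-v)^2$. For $v\le z\le u$, we also have $D(u,v)/D(u,z)=(u-z)^2/(u-v)^2+o(1)$. Integrate from $\Gamma$, insert (33) and exchange the order of integration:

$$y=\frac1{2(u-v)^2}\int_v^uf'(s)^2\int_v^s\big[(s-z)^2-(u-z)^2\big]\,dz\,ds+o(v^{-2n}).$$

The error is of the stated size because $\int_v^u(z^{-2n-1}+u^{-2}z^{1-2n})\,dz\lesssim v^{-2n}$. The inner integral equals $-(u-s)(s-v)(u-v)$. Therefore

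$$\boxed{\ r^2=\bar r^2+\Phi_{\rm bal}+o(v^{-2n})\quad\text{for }av\le u\le\infty,\ }\tag{34}$$

where $\Phi_{\rm bal}$ is exactly the JT expression (5), with $f=-2H_ns^{-n}$.

Eqs. (30) and (34) prove the JT description of the late-time throat. Only one number in the free profile of [12] survives at this order. The vacuum term $2\rho$ in (5) must be replaced by its exact value $\bar r^2-1$, since off the horizon their difference is not small compared with $\Phi_{\rm bal}$. Explicitly, with the errors of (33) and (34):

• *Non-vanishing Aretakis constant:*

$$r\simeq\bar r-\frac{H^2}3\Big(\frac1v-\frac1u\Big)^2,\qquad\varpi\simeq1-\frac{2H^2}3\Big(\frac1{v^3}-\frac1{u^3}\Big).\tag{35}$$

• *Vanishing Aretakis constant:*

$$r\simeq\bar r-\frac{2H_2^2}{15}\Big(\frac1v-\frac1u\Big)^2\Big(\frac3{v^2}+\frac4{uv}+\frac3{u^2}\Big),\qquad\varpi\simeq1-\frac{8H_2^2}5\Big(\frac1{v^5}-\frac1{u^5}\Big).\tag{36}$$

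### C. The boundary conditions and the flux

Near the ${\rm AdS}_2$ boundary a scalar has the form $\sigma_0(t)+\sigma_1(t)/\rho+\dots$. Its boundary value is $\sigma_0$, and the net flux into the throat is $\phi_v^2-\phi_u^2=-\sigma_1\dot\sigma_0$. In the four-dimensional solution we read off these coefficients at a fixed $x$ by

$$\sigma_1=-\bar r^2\phi_x,\qquad\sigma_0=\phi-\sigma_1/\rho .$$

By (9), (19) and (21), $\phi-\chi/\rho$ and its first derivatives are $O(t^{-4+\delta})$ there. To this accuracy $\sigma_0=P_+-P_-$ and $\sigma_1=\chi-\rho\sigma_0$. Eqs. (25) and (26) then give

$$\sigma_0=\frac{4(\beta-2H)+o(1)}{t^3},\qquad\sigma_1=-\frac{4H+o(1)}{t^2}.\tag{37}$$

The leading coefficients do not depend on the radius chosen. Since $\pi/2-U\sim1/t$ on the boundary, the first formula is the third-order vanishing imposed in [12], now with its coefficient.

Next define $E=\varpi-1+\sigma_1^2/4\rho$. By (32) and (37),

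$$E=\frac{2(\alpha^2-\beta^2)}{5t^5}-\frac{\sigma_0\sigma_1}2+o(t^{-5})=\frac{A+o(1)}{10\,t^5},\qquad A=48H(\beta-2H).\tag{38}$$

On $\Gamma$, Eq. (7) gives $\varpi_t=\frac12\Lambda^2\phi_t\phi_x$ exactly, which is the statement $\dot E=-\frac12\sigma_1\dot\sigma_0$. Thus

$$\boxed{\ \int_t^\infty(-\sigma_1\dot\sigma_0)\,dt=-\frac{A+o(1)}{5t^5}.\ }\tag{39}$$

The flux $\delta\mathcal T=-A(\pi/2-U)^2$ of [12] is asymptotic to $-At^{-6}$ in Poincaré time, and has the same integral. This identifies the free parameter of [12] with $A$ in (38). By (20) and (27), it can be computed from data at null infinity.

### D. The constants for small data

We finish with two families of data of amplitude $\epsilon\to0$. In each, the mass is tuned as in [5], so that (9) holds uniformly in $\epsilon$.

**Both signs of the flux occur.** Take $\psi=0$ on $\Sigma_2$ and $\psi=\epsilon\psi_0(r)$ on $\Sigma_1$, with $\psi_0$ vanishing near $r=\Lambda$. The one-form $r^2(\phi_v\,dv-\phi_u\,du)$ is closed. Integrate it around $[1,\infty]\times[1,R]$, integrate by parts on each side, and let $R\to\infty$. The bound $|\psi|\lesssim u^{-3/2}$ for $x\ge0$ justifies the limit, and we get

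$$\int_{\mathcal I^+}\psi_{\mathcal I}\,du_B=2(r\psi)(\infty,1)+2\int_{r(\infty,1)}^\Lambda\psi|_{\Sigma_1}\,dr+2\int_{\mathcal H^+}\lambda\psi\,dv .$$

By (9), the last term is $O(\epsilon^3)$, and so is the effect of inserting $M_B$ on the left. With (15) and (20),

$$H=\epsilon\,\psi_0'(1)+o(\epsilon),\qquad\beta=-4\epsilon\Big(\psi_0(1)+\int_1^\Lambda\psi_0\,dr\Big)+o(\epsilon).\tag{40}$$

The two leading coefficients can be chosen independently. So there are DERNs with $H\alpha\neq0$, for which the rates in (18), (26) and (31) are attained. There are also DERNs with either sign of $A$.

In particular, the late-time flux can point into the throat although the horizon is regular. The positive lower bound on $A$ in [12] comes from continuing one flux profile to early times. It does not constrain the late-time flux of a DERN.

**Backreaction creates an Aretakis constant.** Now take $\psi=0$ on $\Sigma_1$ and compactly supported data $\epsilon\psi_0$ on $\Sigma_2$. The test field with data $\psi_0$ has zero Aretakis constant. Let $g(v)$ be its value on the horizon.

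On each strip $1\le v\le R$, Eq. (9) gives $\mathcal V-V=O(\epsilon^2u^{-2})$. By Gronwall's inequality, $\phi/\epsilon\to g$ in $C^1$ on compact parts of $\mathcal H^+$. On $\mathcal H^+$, Eqs. (7) and (9) also give

$$k=(\varpi-1)+\int_v^\infty(\varpi-1)\,ds+O(\epsilon^4v^{-3+2\delta}),\qquad\frac{\varpi-1}{\epsilon^2}\to-\frac12\int_v^\infty g'(s)^2ds .$$

Since $\eta(1)=0$, Eq. (15) gives $H=\int_1^\infty k\phi\,dv+O(\epsilon^5)$. The bounds (9) allow dominated convergence, so

$$\lim_{\epsilon\to0}\frac H{\epsilon^3}=-\frac12\int_1^\infty g'(s)^2\int_1^s(1+s-v)\,g(v)\,dv\,ds.\tag{41}$$

To see that this can be non-zero, choose $\psi_0=\theta((v-2)/L)$ in ERN coordinates, where $\theta\ge0$ is a non-zero smooth bump supported in $[0,1]$. For $2\le v\le2+L$, Eq. (4) gives $g=\theta+O(L)$ and $g'=\theta'/L+O(1)$. This interval contributes

$$-\frac12\int_0^1\theta'(s)^2\int_0^s\theta(z)\,dz\,ds+O(L)$$

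to (41), and the first term is strictly negative.

On $v=2+L$ the test field satisfies $|\psi|+|Y\psi|\lesssim L$, and it vanishes on the rest of $\Sigma_2$. The linear decay estimates on ERN ([9], reviewed in [5]) give $|g|\lesssim Lv^{-1+\delta}$ and $\int_v^\infty g'^2\lesssim L^2v^{-3+\delta}$ afterwards. The rest of (41) is therefore $O(L^3)$.

So for a sufficiently short pulse, $H\neq0$ for all small $\epsilon>0$. By (18), the scalar then decays like $v^{-1}$ on the horizon and like $t^{-2}$ at fixed radius. The test field with the same data decays at least as fast as $v^{-2}$ and $t^{-3}$ [9].

We close with the limits of these results. They concern spherically symmetric solutions near ERN, and they give leading terms without a rate for the remainder. The flux (39) is determined after integration in time. When $H=0$ we show that $A$ vanishes, but we do not compute the next term of the flux.

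## References

[1] A. Almheiri and J. Polchinski, "Models of AdS₂ backreaction and holography," arXiv:1402.6334.

[2] S. Hadar, "Near-extremal black holes at late times, backreacted," arXiv:1811.01022.

[3] S. Aretakis, "Stability and instability of extreme Reissner–Nordström black hole spacetimes for linear scalar perturbations I, II," arXiv:1110.2007, arXiv:1110.2009.

[4] K. Murata, H. S. Reall and N. Tanahashi, "What happens at the horizon(s) of an extreme black hole?," arXiv:1307.6800.

[5] Y. Angelopoulos, C. Kehle and R. Unger, "Nonlinear stability of extremal Reissner–Nordström black holes in spherical symmetry," arXiv:2410.16234.

[6] Y. Angelopoulos, C. Kehle and R. Unger, "The moduli space of dynamical spherically symmetric black hole spacetimes and the extremal threshold," arXiv:2603.10378.

[7] J. Lucietti, K. Murata, H. S. Reall and N. Tanahashi, "On the horizon instability of an extreme Reissner–Nordström black hole," arXiv:1212.2557.

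[8] A. Ori, "Late-time tails in extremal Reissner–Nordström spacetime," arXiv:1305.1564.

[9] Y. Angelopoulos, S. Aretakis and D. Gajic, "Late-time asymptotics for the wave equation on extremal Reissner–Nordström backgrounds," arXiv:1807.03802.

[10] Y. Angelopoulos, S. Aretakis and D. Gajic, "Horizon hair of extremal black holes and measurements at null infinity," arXiv:1809.10037.

[11] D. Gajic, "Charged scalar fields on Reissner–Nordström spacetimes II: late-time tails and instabilities," arXiv:2603.28861.

[12] A. P. Porfyriadis, C. Rosen and G. Tsaraktsidis, "Approaching a dynamical extreme black hole horizon," arXiv:2512.23629.

[13] J. Luk and S.-J. Oh, "Late time tail of waves on dynamic asymptotically flat spacetimes of odd space dimensions," arXiv:2404.02220.

[14] J. Luk and S.-J. Oh, "Strong cosmic censorship in spherical symmetry for two-ended asymptotically flat initial data II. The exterior of the black hole region," arXiv:1702.05716.
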